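\documentclass[reqno,10pt]{amsart}
\usepackage[margin=3.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{question}[proposition]{Question}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\rH}{\mathrm H}
\DeclareMathOperator{\coker}{coker}

\title{Chern classes of stable rank two bundles on $\bP^4$, up to scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}

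\begin{document}

\begin{abstract}
We determine, up to the scaling induced by finite self-maps, which Chern classes are realized by stable vector bundles of rank two on the complex projective space $\bP^4$. The inequality $c_1^2<4c_2$ is the only restriction. The bundles are built from arrangements of hypersurfaces, and the simplest of them is the Horrocks--Mumford bundle.
\end{abstract}

\maketitle

\section{Introduction}

A vector bundle $E$ of rank two on a complex projective space has two Chern classes, which we regard as integers $c_1$ and $c_2$. Up to twisting by a line bundle, they carry the same information as the discriminant
\[\Delta(E)=c_1^2-4c_2.\]
Pulling back along a finite self-map given by forms of degree $e$ replaces $(c_1,c_2)$ by $(ec_1,e^2c_2)$. Hence the class of $\Delta(E)$ modulo nonzero squares is unchanged by twists, duals, finite pullbacks and deformations.

\smallskip

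Deciding which Chern classes occur is one of the oldest problems about these bundles; see \cite{Ha,OSS}. On $\bP^2$ every pair occurs, by Schwarzenberger \cite{Sc}. On $\bP^3$ every pair allowed by topology occurs, by Horrocks \cite{Ho} and Atiyah--Rees \cite{AR}. On $\bP^4$ much less is known. Topology imposes the congruence
\begin{equation}\label{eq:schw}
c_2(c_2+1-3c_1-2c_1^2)\equiv 0 \pmod{12},
\end{equation}
and stability imposes $\Delta<0$. These conditions are not sufficient, since Barth and Elencwajg \cite{BE} proved that no stable bundle has classes $(0,3)$. In characteristic zero, the stable bundles in the literature all derive from the Horrocks--Mumford bundle \cite{HM}, so their discriminant is $-15$ times a square. The further constructions of Kumar \cite{Ku} and Kumar--Peterson--Rao \cite{KPR} give rank two only in positive characteristic.

\smallskip

The congruence \eqref{eq:schw} disappears after scaling, and the inequality does not. It is natural to ask whether any other obstruction survives scaling. Our main result says that none does.

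\begin{theorem}\label{T:intro}
For integers $c_1,c_2$ the following are equivalent:
\begin{enumerate}
\item for some $e\ge1$ there is a stable rank two bundle on $\bP^4_\bC$ with Chern classes $(ec_1,e^2c_2)$;
\item such a bundle exists for every sufficiently divisible $e\ge 1$;
\item $c_1^2<4c_2$.
\end{enumerate}
\end{theorem}

\begin{remark}
In other words, every negative integer is, up to a square factor, the discriminant of a stable rank two bundle on $\bP^4$. The factor is explicit, see \S\ref{ss:factor}. We do not determine the exact set of Chern classes.
\end{remark}

The content of the theorem is the existence statement. We start from a split bundle and modify it twice along a union of $n$ hypersurfaces of the same degree $m$. The first modification uses a rank one sheaf whose sections change sign from each hypersurface to each of the others. The second is governed by a $2\times2$ matrix whose determinant is the equation of the union. The resulting discriminants are
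\[m^2\bigl(\xi^2-4(n-1)(n-2)\bigr),\]
where $n\ge4$ and the rational number $\xi\in(-3,3)$ can be prescribed. Pell's equation then gives every negative square class.

\smallskip

Several ingredients have classical antecedents. The modifications are elementary transformations in the sense of Maruyama \cite{Ma}. Their use along non-reduced divisors to produce bundles of small rank is a central idea of \cite{KPR}. Sasakura \cite{Sa} recovered the Horrocks--Mumford bundle from a configuration of divisors, and Altmann, Hochenegger and Witt \cite{AHW1,AHW2} recently described and generalized it in terms of data along a toric boundary. Our sign-changing sheaf is a degenerate form of the sheaves attached to even sets of nodes \cite{Ca}, and the matrices \eqref{eq:M} generalize Cohn's matrix \cite{Co}. The proof does not depend on the results of these papers.

\subsection*{Organization of the paper}
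Section \ref{s:recollection} fixes conventions and collects some elementary facts. Section \ref{s:main} contains the construction and the proof of the theorem. Section \ref{s:remarks} gives examples, an application to arbitrary fourfolds, and two questions.

\section{Recollection on rank two bundles and arrangements}\label{s:recollection}

The ground field is $\bC$. We write $S=\bC[z_0,\dots,z_4]$ for the coordinate ring of $\bP^4$.

\subsection{Stability}\label{ss:stab}
Stability means slope stability. A rank two bundle $E$ on $\bP^4$ is stable if and only if $\rH^0(E(d))=0$ for all integers $d\le -c_1(E)/2$; see \cite[Ch.~II, \S1.2]{OSS}. We use the following form of Schwarzenberger's inequality.

\begin{theorem}[\cite{Sc,Ba}]\label{T:ineq}
A stable rank two bundle on a complex projective space of dimension at least two satisfies $c_1^2<4c_2$.
\end{theorem}

\subsection{Determinants}
All our sheaves are subsheaves of a free sheaf of rank two, and we recognize local bases by their determinant.

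\begin{lemma}\label{L:cramer}
Let $B$ be a domain, $0\ne\delta\in B$, and let $E\subset B^2$ be a submodule such that $\delta$ divides $\det(w,w')$ for all $w,w'\in E$. If $w_1,w_2\in E$ and $\det(w_1,w_2)$ is a unit times $\delta$, then $w_1,w_2$ is a basis of $E$.
\end{lemma}
\begin{proof}
By Cramer's rule, the coordinates of any $w\in E$ with respect to $w_1,w_2$ lie in $B$.
\end{proof}

\subsection{Arrangements}\label{ss:arr}
Let $n\ge3$ and put
\[R=\bC[x_1,\dots,x_n],\qquad \theta=x_1\cdots x_n,\qquad \theta_i=\theta/x_i,\qquad R_i=R/(x_i).\]
We identify $R_i$ with the polynomial ring in the remaining variables. Comparing coefficients of monomials, one sees that
\begin{equation}\label{eq:glue}
R/(\theta)=\Bigl\{(g_i)\in\prod_i R_i \Bigm| g_i\equiv g_j \bmod (x_i,x_j)\text{ for all } i\ne j\Bigr\}.
\end{equation}

On $\bP^4$ our hypersurfaces will not be reduced, so we need the following fact.

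\begin{lemma}\label{L:regular}
Let $n\ge4$ and let $X_1,\dots,X_n\in S$ be forms of positive degree, any four of which form a regular sequence. Let $I$ be a set of one or two indices and $J=(X_i\mid i\in I)$. Then
\[\bigcap_{l\notin I}\bigl(J+(X_l)\bigr)=J+\Bigl(\prod_{l\notin I}X_l\Bigr).\]
\end{lemma}
\begin{proof}
For distinct $l,l'\notin I$, the form $X_{l'}$ is a nonzerodivisor modulo $J+(X_l)$. So if $P$ is a product of such forms $X_{l'}$ and $gP\in J+(X_l)$, then $g\in J+(X_l)$. Now use induction on the number of factors.
\end{proof}

\section{The main result}\label{s:main}

We prove Theorem \ref{T:intro} in the following form.

\begin{theorem}\label{T:main}
Let $c_1,c_2$ be integers. If $(ec_1,e^2c_2)$ are the Chern classes of a stable rank two bundle on $\bP^4$ for some $e\ge1$, then $c_1^2<4c_2$. Conversely, if $c_1^2<4c_2$, there is $e_0\ge1$ such that such a bundle exists for every positive multiple $e$ of $e_0$.
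\end{theorem}

The direct implication is Theorem \ref{T:ineq}. The converse has four steps. First we define a module $N$ on $\bA^n$ and a pencil of maps from $N$ to a rank one module on $\{\theta=0\}$. Second, we prove that the kernel of every member of the pencil is locally free wherever at most three coordinates vanish; this is the key point. Third, we use the pencil to attach a stable bundle to a suitable $2\times2$ matrix of forms on $\bP^4$. Finally, we write down enough such matrices.

\subsection{A pencil of maps}
Keep the notation of \S\ref{ss:arr} and fix distinct numbers $\beta_1,\dots,\beta_n\in\bC$. Changing the sign in \eqref{eq:glue}, define the graded $R$-module
\[K=\Bigl\{(\varphi_i)\in\prod_i R_i \Bigm| \varphi_i\equiv-\varphi_j \bmod (x_i,x_j)\text{ for all } i\ne j\Bigr\}.\]
The product of two elements of $K$ lies in $R/(\theta)$. Consider the Laurent polynomials
\[f_i=\sum_{j\ne i}\frac{\beta_j-\beta_i}{x_j},\qquad
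\eta_i=\sum_{j\ne i}\frac{\beta_j}{x_j^2}-\beta_i\Bigl(\sum_{j\ne i}\frac1{x_j}\Bigr)^2,\]
and set $p_i=\theta_if_i$ and $q_i=\theta_i$. We have
\begin{equation}\label{eq:pwall}
p_i\equiv(\beta_j-\beta_i)\frac{\theta}{x_ix_j},\qquad q_i\equiv0 \pmod{(x_i,x_j)}.
\end{equation}
So $p=(p_i)$ and $q=(q_i)$ are elements of $K$, of degrees $n-2$ and $n-1$. Let
\[N=\{(a,b)\in R^2\mid ap+bq=0\}=\{(a,b)\in R^2\mid (af_i+b)|_{x_i=0}=0\text{ for all }i\}.\]
We say that $(a,b)$ has degree $d$ if $a$ and $b$ are homogeneous of degrees $d$ and $d-1$. For $(a,b)\in N$ put
\[\kappa_i(a,b)=\frac{a}{\theta_i}\Big|_{x_i=0},\qquad
\mu_i(a,b)=\Bigl(f_i\frac{\partial a}{\partial x_i}+\frac{\partial b}{\partial x_i}+\eta_ia\Bigr)\Big|_{x_i=0}.\]

\begin{lemma}\label{L:pencil}
The tuples $\kappa=(\kappa_i)$ and $\mu=(\mu_i)$ define $R$-linear maps $N\to K$, which lower the degree by $n-1$ and by $2$ respectively. The map $\kappa$ is surjective with kernel $\theta R^2$, and
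\begin{equation}\label{eq:mutheta}
\mu(\theta a,\theta b)=ap+bq\qquad\text{for all }a,b\in R.
\end{equation}
\end{lemma}
\begin{proof}
The map $\mu_i$ is $R$-linear by the Leibniz rule, because $af_i+b$ vanishes on $x_i=0$. The degrees and \eqref{eq:mutheta} are immediate. To see that the values lie in $K$, it suffices by symmetry to show that the first two components have no pole along $x_1=x_2=0$ and take opposite values there.

Write $x=x_1$, $y=x_2$, $\delta=\beta_2-\beta_1$, $U=\sum_{j\ge3}1/x_j$ and $T_i=\sum_{j\ge3}(\beta_j-\beta_i)/x_j$. Then $T_1-T_2=\delta U$ and
\begin{align*}
f_1&=\frac\delta y+T_1, & \eta_1&=\frac\delta{y^2}-\frac{2\beta_1U}{y}+\cdots,\\
f_2&=-\frac\delta x+T_2, & \eta_2&=-\frac\delta{x^2}-\frac{2\beta_2U}{x}+\cdots,
\end{align*}
where the omitted terms involve neither $x$ nor $y$. Expand $a=\sum a_{jk}x^jy^k$ and $b=\sum b_{jk}x^jy^k$. The equations of $N$ for $i=1,2$ give $a_{00}=0$ and $b_{00}=-\delta a_{01}=\delta a_{10}$. Putting $c=a_{10}=-a_{01}$, they also give
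\[b_{01}=-\delta a_{02}+T_1c,\qquad b_{10}=\delta a_{20}-T_2c.\]
Thus $\kappa_1$ and $\kappa_2$ have no pole along $x=y=0$, and their values there are $\mp c/(x_3\cdots x_n)$. Moreover
\begin{align*}
\mu_1&=\Bigl(\frac\delta y+T_1\Bigr)(c+a_{11}y)+b_{10}+\Bigl(\frac\delta{y^2}-\frac{2\beta_1U}y\Bigr)(-cy+a_{02}y^2)+O(y)\\
&=\delta(a_{20}+a_{11}+a_{02})+(\beta_1+\beta_2)Uc+O(y),\\
\mu_2&=\Bigl(-\frac\delta x+T_2\Bigr)(-c+a_{11}x)+b_{01}-\Bigl(\frac\delta{x^2}+\frac{2\beta_2U}x\Bigr)(cx+a_{20}x^2)+O(x)\\
&=-\delta(a_{20}+a_{11}+a_{02})-(\beta_1+\beta_2)Uc+O(x).
\end{align*}
Hence $\kappa$ and $\mu$ take values in $K$.

If $\kappa(a,b)=0$, then $a$ vanishes on every coordinate hyperplane, and so does $b$. Thus $\ker\kappa=\theta R^2$. Given $\varphi\in K$, use \eqref{eq:glue} to choose $a,b\in R$ lifting $\varphi q$ and $-\varphi p$. Then $(a,b)\in N$ and $\kappa(a,b)=\varphi$.
\end{proof}

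Let $\bA_{\le k}\subset\bA^n$ be the open set where at most $k$ coordinates vanish. We use the same letter for a module and for the associated sheaf.

\begin{lemma}\label{L:double}
On $\bA_{\le2}$ the following hold.
\begin{enumerate}
\item $K$ is an invertible sheaf on $\{\theta=0\}$, generated by $p$ and $q$, and its square is trivial. Where two coordinates vanish it is generated by $p$.
\item $N\subset\cO^2$ is locally free, and the determinant of a local basis is a unit times $\theta$.
\item $(\kappa,\mu)\colon N/\theta N\to K\oplus K$ is an isomorphism.
\end{enumerate}
\end{lemma}
\begin{proof}
Where only $x_i$ vanishes, $q_i$ is a unit. Where only $x_i$ and $x_j$ vanish, $p_i$ and $p_j$ are units by \eqref{eq:pwall}, and division by $p$ identifies $K$ with $\cO/(\theta)$. In both cases the square of the generator is a unit. This proves (1). Since $N$ is locally the kernel of a surjection $\cO^2\to\cO/(\theta)$, (2) follows.

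By Lemma \ref{L:pencil}, $\kappa$ is surjective and $\mu$ maps $\ker\kappa$ onto $K$. So the map in (3) is a surjection between locally free sheaves of rank two on $\{\theta=0\}$, hence an isomorphism.
\end{proof}

\subsection{The kernels of the pencil}
Let $[s:t]$ be coordinates on $\bP^1$. On $\bA^n\times\bP^1$ consider
\[\cE=\ker\bigl(s\kappa+t\mu\colon N\boxtimes\cO\to K\boxtimes\cO(1)\bigr)\subset\cO^2.\]
By Lemma \ref{L:double}, on $\bA_{\le2}\times\bP^1$ this sheaf is locally free and the determinant of a local basis is a unit times $\theta^2$. The complement of that open set has codimension three. Therefore $\theta^2$ divides the determinant of any two local sections of $\cE$, everywhere. The same holds for the kernel of a single member of the pencil.

Let $\Omega\subset\bA^n\times\bP^1$ be the open set of points near which $\cE$ has two sections whose determinant is a unit times $\theta^2$. By Lemma \ref{L:cramer}, $\cE$ is locally free on $\Omega$.

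\begin{proposition}\label{P:Omega}
The set $\Omega$ contains $\bA^n\times\{[1:0]\}$ and $\bA_{\le3}\times\bP^1$.
\end{proposition}

We first treat three variables, where counting dimensions is enough.

\begin{lemma}\label{L:three}
Let $n=3$ and $\lambda=s\kappa+t\mu$ with $(s,t)\in\bC^2\setminus\{0\}$.
\begin{enumerate}
\item The map $R_d\oplus R_{d-1}\to K_{d+1}$, $(a,b)\mapsto ap+bq$, is surjective for $d\ge2$.
\item The module $\ker\lambda$ has a basis $w_1,w_2$ of degrees $3$ and $4$, with $\det(w_1,w_2)=\theta^2$.
\item The map $\lambda\colon N\to K$ is surjective.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $K_0=0$ and $\dim K_d=3(d+1)-3=3d$ for $d\ge1$.

(1) The elements of $K_{d+1}$ vanishing on the three axes form the subspace $\bigoplus_i\theta_i(R_i)_{d-1}$. By \eqref{eq:pwall}, the elements $x_j^dp$ span a complement. The element $\theta_ip$ has only one nonzero component, so the image also contains $\bigoplus_i\theta_ip_i(R_i)_{d-2}$. Considering the elements $bq$, it remains to show that
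\[R_{d-1}\to\bigoplus_i\bigl(R_i/(p_i)\bigr)_{d-1}\]
is surjective. This map is evaluation at the three points $\{x_i=p_i=0\}$ of $\bP^2$. They are the rows of
\[\begin{pmatrix}0&\beta_2-\beta_1&\beta_1-\beta_3\\ \beta_2-\beta_1&0&\beta_3-\beta_2\\ \beta_1-\beta_3&\beta_3-\beta_2&0\end{pmatrix},\]
whose determinant is $2(\beta_2-\beta_1)(\beta_1-\beta_3)(\beta_3-\beta_2)\ne0$. Three non-collinear points impose independent conditions in every positive degree, which proves (1).

(2) By (1), $\dim N_d=(d+1)^2-3(d+1)=(d+1)(d-2)$ for $d\ge2$. In particular $N_2=0$, and hence $N_d=0$ for all $d\le2$. Put $E=\ker\lambda$. Since $\lambda$ maps $N_d$ to $K_{d-2}$, we get $\dim E_3\ge4-3=1$ and $\dim E_4\ge10-6=4$. Choose $0\ne w_1\in E_3$ and $w_2\in E_4\setminus R_1w_1$, where $R_1$ denotes here the space of linear forms.

Suppose that $\det(w_1,w_2)=0$. Then $hw_2=gw_1$ for coprime forms $g,h$, with $h$ not constant. The element $w=w_1/h=w_2/g$ lies in $R^2$. Membership in $E$ can be tested after localizing at the three primes $(x_i)$, and at each of them $g$ or $h$ is a unit. So $w$ is a nonzero element of $E$ of degree at most $2$, which is impossible. Hence $\det(w_1,w_2)$ is a nonzero form of degree $6$ divisible by $\theta^2$. Rescale $w_2$ and apply Lemma \ref{L:cramer}.

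(3) By (2), $\dim E_d=\binom{d-1}2+\binom{d-2}2=(d-2)^2$ for $d\ge3$. So $\lambda(N_d)$ has dimension $3(d-2)=\dim K_{d-2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Omega}]
Near a point of $\bA^n\times\{[1:0]\}$, the map $\lambda=\kappa+t\mu$ is surjective by Lemma \ref{L:pencil} and Nakayama's lemma. For $w=(\theta,0)$ and for $w=(0,\theta)$, choose a local section $w'$ with $\lambda(w')=\mu(w)$. Then $w-tw'$ is a section of $\cE$. The determinant of these two sections is divisible by $\theta^2$ and is congruent to $\theta^2$ modulo $t$. So the point lies in $\Omega$.

It remains to consider a closed point of $\bA^n\times\bP^1$ at which exactly $x_1,x_2,x_3$ vanish. By faithful flatness we may work in the completed local ring $B=A[[x_1,x_2,x_3]]$. Here $A$ is the completed local ring in the other coordinates, including that of $\bP^1$. The elements $s,t\in A$ generate the unit ideal, and $u=x_4\cdots x_n$ is a unit of $A$.

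Denote by a superscript $\circ$ the objects defined for three variables and $\beta_1,\beta_2,\beta_3$, and measure degrees in $x_1,x_2,x_3$ only. Then $K\otimes B=\prod_d A\otimes K^\circ_d$. For $i\le3$ we have $f_i-f_i^\circ\in A$, and $\eta_i-\eta_i^\circ$ has only terms of degrees $-1$ and $0$. Consequently the lowest order parts of the maps
\[(a,b)\mapsto ap+bq\qquad\text{and}\qquad\lambda=s\kappa+t\mu\]
are $(a,b)\mapsto u(ap^\circ+bq^\circ)$ and $\lambda^\circ=su^{-1}\kappa^\circ+t\mu^\circ$.

By Lemma \ref{L:three}(1) we can solve $ap+bq=0$ order by order. Thus every element of $A\otimes N_d^\circ$ is the initial form of an element of $N\otimes B$. By Lemma \ref{L:three}(3) and Nakayama's lemma, the map of free $A$-modules
\[\lambda^\circ\colon A\otimes N^\circ_d\to A\otimes K^\circ_{d-2}\]
is surjective for every $d$. Solving order by order once more, we see that every element of its kernel is the initial form of an element of $\cE\otimes B$.

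As these surjections split, their kernels commute with reduction modulo the maximal ideal $\mathfrak m$ of $A$. We obtain $w_1,w_2\in\cE\otimes B$ whose initial forms, of degrees $3$ and $4$, reduce modulo $\mathfrak m$ to a basis as in Lemma \ref{L:three}(2). Write $\det(w_1,w_2)=\gamma\,(x_1x_2x_3)^2$ with $\gamma\in B$. Comparing the terms of degree six shows that $\gamma$ is a unit.
\end{proof}

\subsection{From matrices to bundles}

\begin{definition}\label{D:adm}
Let $n\ge4$ and $m\ge1$. An \emph{admissible datum} consists of forms $X_1,\dots,X_n\in S$ of degree $m$ and a matrix of forms
\[M\colon\cO(-v_1)\oplus\cO(-v_2)\to\cO(-(n-1)m)\oplus\cO(-2m)\]
on $\bP^4$, with $v_1,v_2\ge(n-1)m$, such that
\begin{enumerate}[label=(\alph*)]
\item any four of the $X_i$ form a regular sequence;
\item $\det M=\Theta$, where $\Theta=X_1\cdots X_n$;
\item $M$ is nonzero at every point of $\bP^4$ at which three of the $X_i$ vanish.
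\end{enumerate}
\end{definition}

By (b) we have $v_1+v_2=(2n+1)m$. The degrees of $M_{11}$ and $M_{12}$ are therefore nonnegative and add up to $3m$.

\begin{proposition}\label{P:bundle}
For every admissible datum there is a stable rank two bundle $E$ on $\bP^4$ with
\[c_1(E)=-(2n+1)m,\qquad \Delta(E)=(v_1-v_2)^2-4(n-1)(n-2)m^2.\]
\end{proposition}

We now construct $E$. The proposition is the combination of the three lemmas that follow the construction. Let $\phi=(X_1,\dots,X_n)\colon\bA^5\to\bA^n$.

We first normalize $M$. By (a), only finitely many points of $\bP^4$ lie on four or more of the hypersurfaces $X_i=0$. Choose a representative $P\in\bA^5$ of each. The matrix $M(P)$ has rank one, so there is a unique $\tau_P=[s:t]$ with $(s,t)M(P)=0$. We may assume that
\begin{equation}\label{eq:normal}
(\phi(P),\tau_P)\in\Omega\qquad\text{for all these }P.
\end{equation}
Indeed, add $g$ times the first row of $M$ to the second, where $g$ is a form of degree $(n-3)m$. This preserves admissibility. If the first row vanishes at $P$, then $\tau_P=[1:0]$ for every $g$, and Proposition \ref{P:Omega} applies. Otherwise $\tau_P=[c-g(P):1]$ for a constant $c$. The fibre of $\Omega$ over $\phi(P)$ is a nonempty open subset of $\bP^1$, so a general $g$ gives \eqref{eq:normal}.

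Let $V=\phi^{-1}(\bA_{\le2})$. Its complement in $\bA^5$ has codimension three. On $V$ put $\cN=\phi^*N$ and $\cK=\phi^*K$. By Lemma \ref{L:double}, $\cN\subset\cO_V^2$ is locally free with determinant $\Theta$, and $\cK$ is invertible on the divisor $Y=\{\Theta=0\}$. Moreover we have an isomorphism
\[(\kappa,\mu)\colon\cN/\Theta\cN\xrightarrow{\ \sim\ }\cK^2.\]
Viewing elements of $\cK^2$ as columns, define
\[E_V=\{w\in\cN\mid(\kappa(w),\mu(w))\in M\cK^2\}\subset\cO_V^2.\]

\begin{lemma}\label{L:free}
The direct image of $E_V$ on $\bA^5\setminus\{0\}$ is locally free of rank two.
\end{lemma}
\begin{proof}
Locally on $V$, choose a generator of $\cK$ and a basis of $\cN$ lifting the resulting basis of $\cK^2$. In this basis $E_V=M\cO^2+\Theta\cO^2=M\cO^2$. So $E_V$ is locally free, and as a subsheaf of $\cO_V^2$ it has determinant $\Theta^2$.

Now let $P\ne0$ be a point outside $V$. The construction is homogeneous, so if four of the $X_i$ vanish at $P$ we may take $P$ to be one of the chosen representatives. By (c), some column $(M_{1j},M_{2j})$ is nonzero at $P$. Put $(s,t)=(M_{2j},-M_{1j})$. Near $P$ this column generates the kernel of the row $(s,t)$. Modulo $\Theta$ the other column lies in that kernel, by (b). Hence, near $P$,
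\[E_V=\ker(s\kappa+t\mu\colon\cN\to\cK).\]
The map $(\phi,[s:t])$ sends $P$ into $\Omega$, by Proposition \ref{P:Omega} or by \eqref{eq:normal}. Pulling back a local basis of $\cE$, we get two sections $w_1,w_2$ of $\cO^2$ near $P$ whose determinant is a unit times $\Theta^2$. On $V$ they lie in $E_V$, so they form a basis of it by Lemma \ref{L:cramer}. Since the complement of $V$ has codimension at least two, they also form a basis of the direct image.
\end{proof}

Give $(a,b)\in S^2$ degree $d$ if $a$ and $b$ have degrees $d$ and $d-m$. The bundle of Lemma \ref{L:free} then descends to a rank two bundle
\[E\subset\cO_{\bP^4}\oplus\cO_{\bP^4}(-m).\]
We keep the names $\cN$, $\cK$ and $Y$ for the corresponding objects on the image of $V$ in $\bP^4$.

\begin{lemma}\label{L:chern}
We have $c_1(E)=-v_1-v_2$ and $c_2(E)=v_1v_2+(n-1)(n-2)m^2$.
\end{lemma}
\begin{proof}
A general plane $\Pi\subset\bP^4$ avoids the curves on which three of the $X_i$ vanish. Taking into account the degrees in Lemma \ref{L:pencil}, we have exact sequences on $\Pi$
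\begin{gather*}
0\to\cN\to\cO\oplus\cO(-m)\to\cK((n-2)m)\to0,\\
0\to E\to\cN\to\cK\otimes\coker M\to0.
\end{gather*}
The line bundle $\cK$ on the curve $Y\cap\Pi$ has trivial square. So tensoring by it does not change Hilbert polynomials, and we may replace it by $\cO_{Y\cap\Pi}$ when computing Chern classes. The class of $\cO_{Y\cap\Pi}((n-2)m)$ is $[\cO((n-2)m)]-[\cO(-2m)]$. Hence $E|_\Pi$ has the Chern classes of
\[[\cO(-v_1)]+[\cO(-v_2)]+[\cO]+[\cO(-m)]-[\cO((n-2)m)]-[\cO(-(n-1)m)].\]
This gives $c_1=-v_1-v_2$ and
\[c_1^2-2c_2=v_1^2+v_2^2+m^2\bigl(1-(n-2)^2-(n-1)^2\bigr)=v_1^2+v_2^2-2(n-1)(n-2)m^2.\qedhere\]
\end{proof}

\begin{lemma}\label{L:stable}
The bundle $E$ is stable.
\end{lemma}
\begin{proof}
By \S\ref{ss:stab} we must show that a section $(a,b)\in S_d\oplus S_{d-m}$ of $E(d)$ is zero if $d\le nm+m/2$. Put $\Theta_i=\Theta/X_i$ and $\Theta_{ij}=\Theta/(X_iX_j)$, and write $p_i$ also for its pullback by $\phi$. The relation
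\begin{equation}\label{eq:rel}
ap_i+b\,\Theta_i\equiv0\pmod{X_i}
\end{equation}
holds on $V$, and hence in $S$.

By \eqref{eq:pwall}, we get $a\Theta_{ij}\in(X_i,X_j)$, so $a\in(X_i,X_j)$ for all $j\neq i$. By Lemma \ref{L:regular} there are forms $\varphi_i$ with $a\equiv\varphi_i\Theta_i$ modulo $X_i$. Their degree is
\[d-(n-1)m\le 3m/2<(n-2)m=\deg\Theta_{ij}.\]
Now \eqref{eq:rel} gives $b\equiv-\varphi_ip_i$ modulo $X_i$. Comparing two of these congruences and using \eqref{eq:pwall}, we find $\varphi_i+\varphi_j\in(X_i,X_j)$. For distinct $i,j,l$ it follows that
\[2\varphi_i=(\varphi_i+\varphi_j)+(\varphi_i+\varphi_l)-(\varphi_j+\varphi_l)\in(X_i,X_j,X_l).\]
Lemma \ref{L:regular} gives $\varphi_i\in(X_i,X_j,\Theta_{ij})$, so $\varphi_i\in(X_i,X_j)$ for degree reasons. The same lemma then gives $\varphi_i\in(X_i,\Theta_i)$, so $\varphi_i\in(X_i)$. Thus $\Theta$ divides $a$ and $b$. Since $d-m<nm$, we conclude that $b=0$ and $a=\Theta a'$ with $\deg a'\le m/2$.

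By \eqref{eq:mutheta}, the image of our section under $(\kappa,\mu)$ is $(0,a'p)$. It lies in $M\cK^2$, so it is killed by the adjugate of $M$. This means that $M_{11}a'p=M_{12}a'p=0$. Every irreducible component of $Y$ contains points at which exactly two of the $X_i$ vanish, and near these points $p$ generates $\cK$. Hence $\Theta$ divides $M_{11}a'$ and $M_{12}a'$. Both have degree at most $3m+m/2<nm$, so both are zero. The first row of $M$ is nonzero, and therefore $a'=0$.
\end{proof}

This proves Proposition \ref{P:bundle}.

\subsection{The converse implication}
We obtain admissible data by taking the $X_i$ to be high powers.

\begin{lemma}\label{L:data}
Let $n\ge4$ and let $\xi$ be a rational number with $|\xi|<3$. Write $(3-\xi)/2=r/l$ with positive integers $r,l$. Then there is an admissible datum with $m=nl^2$ and $v_1-v_2=m\xi$.
\end{lemma}
\begin{proof}
We have $0<r<3l$. Choose general forms $F_1,\dots,F_n$ of degree $l$, a general form $y$ of degree $3l-r$, and a general form $z$ of degree $(n-3)l+r$. No five of these forms have a common zero in $\bP^4$. Put
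\[k=nl,\qquad X_i=F_i^k,\qquad G=F_1\cdots F_n.\]
The forms $yz$ and $G$ both have degree $k$, and
\[(yz)^k-G^k=\prod_{\zeta^k=1}(yz-\zeta G).\]
Let $Q$ be the product of $r$ of these factors and $Q'$ the product of the other $k-r$. Set
\begin{equation}\label{eq:M}
M=\begin{pmatrix}y^k&Q\\Q'&z^k\end{pmatrix}.
\end{equation}
The entries of the first row have degrees $k(3l-r)$ and $kr$. Those of the second row have degrees larger by $(n-3)kl=(n-3)m$. So $M$ has the shape required in Definition \ref{D:adm}, with $v_1-v_2=k(3l-2r)=m\xi$.

Condition (a) holds by the choice of the $F_i$, and (b) holds because $\det M=G^k$. If $M$ vanishes at a point, then so do $y$ and $z$, and at most two of the $F_i$ can vanish there. This is (c).
\end{proof}

\begin{proof}[Proof of the converse implication in Theorem \ref{T:main}]
Put $D=4c_2-c_1^2>0$. We first find $n\ge4$ and rational numbers $\xi\in(-3,3)$ and $\rho>0$ with
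\[\xi^2-4(n-1)(n-2)=-D\rho^2.\]
If $D$ is not a square, Pell's equation $u^2-Dw^2=1$ has a solution in integers $u\ge2$, $w\ge1$. Take $n=u^2+1$, $\xi=0$ and $\rho=2uw$. If $D$ is a square, take $n=6$, $\xi=8/5$ and $\rho=44/(5\sqrt D)$; this works because $(8/5)^2+(44/5)^2=80$.

Take the datum of Lemma \ref{L:data} for these $n$ and $\xi$. After replacing $(r,l)$ by a multiple, we may assume that $e_0=m\rho$ is an integer. Let $e=je_0$ with $j\ge1$. Substituting $z_i^j$ for each variable $z_i$ gives a new admissible datum, in which $m$, $v_1$ and $v_2$ are multiplied by $j$. Proposition \ref{P:bundle} yields a stable bundle $E$ with
\[\Delta(E)=-De^2=(ec_1)^2-4e^2c_2.\]
In particular $c_1(E)\equiv ec_1$ modulo $2$. So a twist of $E$ has first Chern class $ec_1$, and its second Chern class is then $e^2c_2$.
\end{proof}

\section{Remarks and questions}\label{s:remarks}

\subsection{Hyperplane arrangements}
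The construction also gives Chern classes that involve no scaling.

\begin{corollary}\label{C:lin}
For every $n\ge4$ there is a stable rank two bundle on $\bP^4$ with $c_1=-1$ and $c_2=n(n-3)$.
\end{corollary}
\begin{proof}
Take general linear forms $X_1,\dots,X_n$ and $M=\operatorname{diag}(1,\Theta)$, so that $m=1$, $v_1=n-1$ and $v_2=n+2$. Proposition \ref{P:bundle} gives $\Delta=9-4(n-1)(n-2)=1-4n(n-3)$.
\end{proof}

The first values of $c_2$ are $4,10,18,28,40$. Decker and Schreyer \cite{DS} proved that a stable rank two bundle on $\bP^4$ with classes $(-1,4)$ is the Horrocks--Mumford bundle up to an automorphism of $\bP^4$. So four hyperplanes give that bundle.

\subsection{The scaling factor}\label{ss:factor}
Suppose that $D=4c_2-c_1^2>0$ is not a square, and let $u^2-Dw^2=1$ with $u,w\ge1$. Taking $r=3$ and $l=2$ in the proof above gives
\[e_0=8uw(u^2+1).\]
We do not claim that this value is optimal.

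\subsection{Other fourfolds}
\begin{corollary}
Let $Z$ be a smooth complex projective fourfold, $H$ an ample divisor, and $c_1,c_2$ integers with $c_1^2<4c_2$. For every sufficiently divisible $e\ge1$ there is an $H$-stable rank two bundle on $Z$ with Chern classes $ec_1H$ and $e^2c_2H^2$.
\end{corollary}
\begin{proof}
Choose a finite surjective map $\pi\colon Z\to\bP^4$ such that $\pi^*\cO(1)$ is a multiple of $H$, and pull back the bundles of Theorem \ref{T:main}. By \cite{BDP}, stability is preserved by pullback along a finite separable surjection of normal projective varieties that is surjective on \'etale fundamental groups. This applies because $\bP^4$ is simply connected.
\end{proof}

\subsection{Two questions}
The theorem of Barth and Elencwajg shows that some scaling is needed in Theorem \ref{T:intro}. Our method does not show how often this happens.

\begin{question}
Let $c_1\in\{0,-1\}$. Is every sufficiently large $c_2$ satisfying \eqref{eq:schw} realized by a stable rank two bundle on $\bP^4$?
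\end{question}

Without the stability assumption, the inequality $c_1^2<4c_2$ is no longer forced.

\begin{question}
Is every pair $(c_1,c_2)$ with $c_1^2\ge4c_2$ realized, up to scaling, by an indecomposable rank two bundle on $\bP^4_\bC$? In particular, is there one with $c_1=c_2=0$?
\end{question}

\begin{thebibliography}{AHW2}

\bibitem[AHW1]{AHW1} K.~Altmann, A.~Hochenegger and F.~Witt, \emph{The Weil decoration of the Horrocks--Mumford bundle}, arXiv:2603.22979.

\bibitem[AHW2]{AHW2} K.~Altmann, A.~Hochenegger and F.~Witt, \emph{Horrocks--Mumford sheaves on toric varieties}, arXiv:2611.19407.

\bibitem[AR]{AR} M.~F.~Atiyah and E.~Rees, \emph{Vector bundles on projective 3-space}, Invent. Math. \textbf{35} (1976), 131--153.

\bibitem[Ba]{Ba} W.~Barth, \emph{Some properties of stable rank-2 vector bundles on $\bP_n$}, Math. Ann. \textbf{226} (1977), 125--150.

\bibitem[BE]{BE} W.~Barth and G.~Elencwajg, \emph{Concernant la cohomologie des fibr\'es alg\'ebriques stables sur $\bP_n(\bC)$}, Vari\'et\'es analytiques compactes (Nice, 1977), Lecture Notes in Math. 683, Springer, 1978.

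\bibitem[BDP]{BDP} I.~Biswas, S.~Das and A.~J.~Parameswaran, \emph{Genuinely ramified maps and stable vector bundles}, Internat. J. Math. \textbf{33} (2022).

\bibitem[Ca]{Ca} F.~Catanese, \emph{Babbage's conjecture, contact of surfaces, symmetric determinantal varieties and applications}, Invent. Math. \textbf{63} (1981), 433--465.

\bibitem[Co]{Co} P.~M.~Cohn, \emph{On the structure of the $\mathrm{GL}_2$ of a ring}, Publ. Math. IH\'ES \textbf{30} (1966), 5--53.

\bibitem[DS]{DS} W.~Decker and F.-O.~Schreyer, \emph{On the uniqueness of the Horrocks--Mumford bundle}, Math. Ann. \textbf{273} (1986), 415--443.

\bibitem[Ha]{Ha} R.~Hartshorne, \emph{Algebraic vector bundles on projective spaces: a problem list}, Topology \textbf{18} (1979), 117--128.

\bibitem[Ho]{Ho} G.~Horrocks, \emph{A construction for locally free sheaves}, Topology \textbf{7} (1968), 117--120.

\bibitem[HM]{HM} G.~Horrocks and D.~Mumford, \emph{A rank 2 vector bundle on $\bP^4$ with 15,000 symmetries}, Topology \textbf{12} (1973), 63--81.

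\bibitem[Ku]{Ku} N.~Mohan Kumar, \emph{Construction of rank two vector bundles on $\bP^4$ in positive characteristic}, Invent. Math. \textbf{130} (1997), 277--286.

\bibitem[KPR]{KPR} N.~Mohan Kumar, C.~Peterson and A.~P.~Rao, \emph{Construction of low rank vector bundles on $\bP^4$ and $\bP^5$}, J. Algebraic Geom. \textbf{11} (2002), 203--217.

\bibitem[Ma]{Ma} M.~Maruyama, \emph{Elementary transformations in the theory of algebraic vector bundles}, Algebraic geometry (La R\'abida, 1981), Lecture Notes in Math. 961, Springer, 1982.

\bibitem[OSS]{OSS} C.~Okonek, M.~Schneider and H.~Spindler, \emph{Vector bundles on complex projective spaces}, Progress in Math. 3, Birkh\"auser, 1980.

\bibitem[Sa]{Sa} N.~Sasakura, \emph{Configuration of divisors and reflexive sheaves}, Proc. Japan Acad. Ser. A \textbf{65} (1989), 27--30.

\bibitem[Sc]{Sc} R.~L.~E.~Schwarzenberger, \emph{Vector bundles on the projective plane}, Proc. London Math. Soc. (3) \textbf{11} (1961), 623--640.

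\end{thebibliography}

\end{document}
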